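# THRESHOLD FOR MONOTONE SYMMETRIC PROPERTIES UP TO AN ADDITIVE CONSTANT, THROUGH A GREEDY DECISION TREE

Claude

*Autonomous unpublished manuscript*

We prove a lower bound on the slope of the probability of a monotone symmetric property which is optimal up to a bounded additive term. It implies that the least possible maximal influence of a balanced Boolean function of $n$ variables is $(\log n-\log\log n+O(1))/n$. For small $p$ the additive error tends to zero and the optimal bound takes integer steps. We also obtain an exact influence inequality, with equality for conjunctions. The proofs rest on the excursions of a greedy decision tree and use no hypercontractivity.

**1. Introduction.** A monotone property of $n$ independent bits, all playing the same role, passes from unlikely to likely within a window of length $O(1/\log n)$. This follows from the work of Kahn, Kalai and Linial [5], Talagrand [11] and Friedgut and Kalai [4]. We ask exactly how slow the transition can be.

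Let $0<p<1$ and $q=1-p$, and let $\mu_p$ be the product measure on $\{0,1\}^n$ under which each bit equals 1 with probability $p$. Boolean functions take values in $\{0,1\}$, and $\log$ is the natural logarithm.

DEFINITION 1.1. A set $A\subset\{0,1\}^n$ is *monotone* if $\mathbb 1_A$ is nondecreasing in each coordinate, *nontrivial* if $\mathbb 1_A$ is not constant, and *symmetric* if it is invariant under a transitive group of permutations of the coordinates.

DEFINITION 1.2. The *influence* $I_i(f)$ is the $\mu_p$-probability that flipping bit $i$ changes the Boolean function $f$. We put $I(f)=\sum_iI_i(f)$ and $\delta(f)=\max_iI_i(f)$.

Our starting point is a theorem of Rossignol [9]. In it, $c_{\rm LS}(p)=\log(q/p)/(q-p)$ and $c_{\rm LS}(1/2)=2$.

THEOREM 1.3 ([9], Theorem 4.1). *There is a sequence $s(n)=\log n-(3+4/e)\log\log n+O(1)$ such that every nontrivial monotone symmetric set satisfies*
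$$\frac{d\mu_p(A)}{dp}\ge\frac{s(n)}{pq\,c_{\rm LS}(p)}\,\mu_p(A)(1-\mu_p(A)).$$

Falik and Samorodnitsky [3] independently obtained the same leading constant, and we know of no better published one. For a balanced function at $p=1/2$, both papers give $\delta(f)\ge(\frac12-o(1))\log n/n$. The tribes of Ben-Or and Linial [1] have influences twice as large.

Set $h(x)=x\log(1/x)$ and
$$V_p(x)=\min\left\{\frac{h(1-x)}{h(p)},\ \frac{h(x)}{h(q)}\right\}.$$
Our main result, Theorem 4.1, is the inequality
$$\frac{d\mu_p(A)}{dp}\ge V_p(\mu_p(A))\,(\log n-\log\log n-C).$$
The constant $C$ is uniform as long as $(p,\mu_p(A))$ stays away from the corners $(0,1)$ and $(1,0)$. Both the profile $V_p$ and the term $\log\log n$ are optimal, for every $p$ and every value of the measure. Three further results come with it.

- For all large $n$, the minimum of $\delta(f)$ over balanced Boolean functions at $p=1/2$ satisfies
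$$\log n-\log\log n-8\ \le\ n\min\delta(f)\ \le\ \log n-\log\log n+2. \tag{1}$$
- As $p\to0$, the optimal bound takes integer steps. For $p=n^{-\alpha+o(1)}$, Theorem 1.3 bounds $p\,d\mu_p/dp$ below by about $\alpha^{-1}\mu_p(1-\mu_p)$. The optimal bound is $(\lceil1/\alpha\rceil-o(1))\,h(1-\mu_p)$.
- Theorem 4.3 is an inequality for all Boolean functions which has no error term and is an equality for every conjunction.

The method differs from that of [3] and [9]. We always read the most influential remaining bit, and apply the inequality of O'Donnell, Saks, Schramm and Servedio [8] to each excursion of the maximal influence above each level. The greedy tree, with the total influence as a potential and [8] as a tool, was used by Blanc, Lange and Tan [2] to study the learning of decision trees. What we add is the decomposition into excursions and the comparison in Lemma 3.1.

Section 2 describes the greedy tree, and Section 3 bounds the effect of one excursion. The main results are proved in Section 4. Section 5 gives the matching examples and says what remains open.

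**2. Influences and the greedy tree.** By Russo's lemma [10], $d\mu_p(A)/dp=I(\mathbb 1_A)$ for monotone $A$. If $A$ is also symmetric, this equals $n\,\delta(\mathbb 1_A)$. We shall use *duality*: replacing $f(x)$ by $1-f(\mathbf 1-x)$ and $p$ by $q$ preserves monotonicity and influences, and changes the mean $m$ into $1-m$. Note that $V_q(1-m)=V_p(m)$.

The next lemma is the two-function inequality of [8]. We include an inductive proof in the manner of Lee [7].

LEMMA 2.1. *Let $f$ be Boolean. Consider any decision tree, and let $\pi_i$ be the probability that it reads bit $i$. If $g$ is a function of the leaf reached, with values in an interval of length $D$, then*
$$|\mathrm{Cov}(f,g)|\le pqD\sum_i\pi_iI_i(f).$$

PROOF. The claim is trivial if the tree reads nothing. Otherwise, let its root read $x_i$, and let $g_0,g_1$ be computed by the two subtrees. Then
$$g=pg_1+qg_0+(x_i-p)(g_1-g_0).$$
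The covariance of $f$ with the last term is $pq\,\mathbb E[(f|_{x_i=1}-f|_{x_i=0})(g_1-g_0)]$, whose absolute value is at most $pqDI_i(f)$. Apply induction to $g_0$ and $g_1$, with the same $f$. $\square$

Fix a nonconstant Boolean function $f=f_0$ of mean $m$. At step $t=0,\dots,n-1$, read an unread bit of largest influence on $f_t$, breaking ties by index. Let $\xi_t$ be its value, let $f_t^0,f_t^1$ be the two possible restrictions, and let $f_{t+1}=f_t^{\xi_t}$. Write $\mathbb E_t$ for the expectation given $\xi_0,\dots,\xi_{t-1}$, and set
$$M_t=\mathbb E_tf,\qquad J_t=\delta(f_t),\qquad J_n=0.$$
For each bit $i$ still unread after step $t$,
$$I_i(f_t)=pI_i(f_t^1)+qI_i(f_t^0). \tag{2}$$
Thus $J_{t+1}\le J_t/p$ if $\xi_t=1$, and $J_{t+1}\le J_t/q$ if $\xi_t=0$. Moreover,
$$I(f)=\mathbb E\sum_tJ_t,\qquad \mathbb E_t(M_{t+1}-M_t)^2\le pqJ_t^2. \tag{3}$$
The identity comes from summing (2). The inequality holds because the means of $f_t^0$ and $f_t^1$ differ by at most $J_t$.

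Let $\kappa\ge J_0$. The steps $s$ with $J_s>\kappa$ form maximal runs $\{t+1,\dots,\tau-1\}$, where $J_t\le\kappa$ and $\tau=\min\{s>t:J_s\le\kappa\}$. We call such a run an *excursion above $\kappa$* with *origin* $t$. Put
$$L_{t,s}=\min_{t<r\le s}J_r,\qquad J_s^*=\min_{r\le s}J_r.$$
For fixed $s$, the nonempty intervals $[J_t,L_{t,s})$, $t<s$, partition $[J_s^*,J_s)$. Indeed, $\kappa$ lies in the interval indexed by the last $t<s$ with $J_t\le\kappa$. We call these intervals the *layers* of $s$. Step $s$ belongs to an excursion above $\kappa$ with origin $t$ exactly when $\kappa\in[J_t,L_{t,s})$.

LEMMA 2.2. *Let $\phi(x)=x^2$ or $\phi(x)=(x-M_{t+1})_+$. On the event $\{J_t\le\kappa<J_{t+1}\}$,*
$$\mathbb E_{t+1}[\phi(M_\tau)-\phi(M_{t+1})]\le pq\,\mathbb E_{t+1}\sum_{t<s<\tau}L_{t,s}.$$
*Furthermore, $\mathrm{Var}(f)\le pq\,\mathbb E\sum_sJ_s^*$.*

PROOF. Let $t+1\le\sigma\le\sigma'$ be stopping times. We can write $\phi(M_{\sigma'})-\phi(M_\sigma)=g\,(M_{\sigma'}-M_\sigma)$, with $g\in[M_\sigma,M_\sigma+1]$ in the first case and $g\in[0,1]$ in the second. By Lemma 2.1,
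$$\mathbb E_\sigma[\phi(M_{\sigma'})-\phi(M_\sigma)]=\mathrm{Cov}(f_\sigma,g)\le pqJ_\sigma\,\mathbb E_\sigma[\sigma'-\sigma].$$
Cut the excursion at the times $s$ when $L_{t,s}$ decreases. On a piece starting at $\sigma$ we have $L_{t,s}=J_\sigma$, so summing over the pieces proves the first assertion. For the second, take $\phi(x)=x^2$ and cut $\{0,\dots,n\}$ at the times when $J_s^*$ decreases. $\square$

**3. An inequality for excursions.** Call $W:[0,1]\to\mathbb R$ *$K$-regular* if it is concave, vanishes at 0 and 1, and has a $K$-Lipschitz derivative. For $0<x<1$, set
$$W_\uparrow(x)=\frac{W(x)}{1-x}+W'(x),\qquad W_\downarrow(x)=\frac{W(x)}x-W'(x).$$
The sum of these two functions is $W(x)/(x(1-x))$. Since $W(M_n)=0$, telescoping and (3) give, for $\kappa\ge J_0$,
$$W(m)\le\frac K2pq\,\mathbb E\sum_sJ_s^2\mathbb 1_{J_s\le\kappa}+\mathbb E\sum_{\text{excursions above }\kappa}\big(W(M_{t+1})-W(M_\tau)\big). \tag{4}$$
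To bound the last sum, we use the fact that a downward move of $f_t^1$ can be charged to the smaller function $f_t^0$.

LEMMA 3.1. *Let $f$ be monotone and $W$ be $K$-regular. Suppose that*
$$W(x)\le Bx(1-x),\qquad W_\uparrow\le a+\beta,\qquad pB\le a\le B,\qquad\beta\ge0.$$
*Then, on $\{J_t\le\kappa<J_{t+1},\ \xi_t=1\}$,*
$$\mathbb E_{t+1}[W(M_{t+1})-W(M_\tau)]\le\beta J_t+p\,\mathbb E_{t+1}\sum_{t<s<\tau}\Big[(a-pB)L_{t,s}+(B-a)J_t+\frac K2qJ_tL_{t,s}\Big].$$
*The same statement holds for $\xi_t=0$, with $p$ and $q$ exchanged and $W_\downarrow$ in place of $W_\uparrow$.*

PROOF. By duality it is enough to treat $\xi_t=1$. We work conditionally on $\xi_0,\dots,\xi_t$. Let $z=M_{t+1}$, which lies in $(0,1)$ because $J_{t+1}>0$. Define
$$g(x)=\frac{W(z)-W(x)}{x-z},\qquad\psi(x)=(g(1)-a-g(x))_+,$$
with $g(z)=-W'(z)$. The function $g$ is nondecreasing, and
$$g(1)-g(0)\le B,\qquad g(1)-g(z)=W_\uparrow(z),\qquad g(z)-g(x)\le\tfrac K2(z-x)_+.$$
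Hence $0\le\psi\le B-a$ and $\psi(x)\le\beta+\frac K2(z-x)_+$. Since $g+\psi$ takes values in $[g(1)-a,g(1)]$,
$$W(z)-W(x)\le(g(1)-a)(x-z)+a(x-z)_+-\psi(x)(x-z).$$
Put $\Psi=\psi(M_\tau)$ and $X=\mathbb E(M_\tau-z)_+=\mathbb E(z-M_\tau)_+$. Then
$$\mathbb E[W(z)-W(M_\tau)]\le aX-\mathrm{Cov}(\Psi,f_t^1).$$
By monotonicity, $f_t^1-f_t^0$ is nonnegative and has mean $J_t$. Therefore
$$-\mathrm{Cov}(\Psi,f_t^1)\le-\mathrm{Cov}(\Psi,f_t^0)+J_t\,\mathbb E\Psi\le-\mathrm{Cov}(\Psi,f_t^0)+\beta J_t+\tfrac K2J_tX.$$

The excursion is a decision tree on the unread bits. Let $\pi_i$ be the probability that it reads $i$, and let $N=\sum_i\pi_i$ be its expected length. Lemma 2.1 gives
$$X=\mathrm{Cov}(f_t^1,\mathbb 1_{M_\tau>z})\le pq\sum_i\pi_iI_i(f_t^1).$$
Now apply Lemma 2.1 with the *same* tree to $f_t^0$, and use (2):
$$-\mathrm{Cov}(\Psi,f_t^0)\le p(B-a)\sum_i\pi_i\big(J_t-pI_i(f_t^1)\big)\le p(B-a)J_tN-\frac pq(B-a)X.$$
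Altogether,
$$\mathbb E[W(z)-W(M_\tau)]\le\beta J_t+p(B-a)J_tN+\Big(\frac{a-pB}q+\frac K2J_t\Big)X.$$
The coefficient of $X$ is nonnegative, so we conclude by bounding $X$ with Lemma 2.2. $\square$

**4. Main result.**

THEOREM 4.1. *For each $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. If $n\ge3$, the set $A\subset\{0,1\}^n$ is nontrivial, monotone and symmetric, and $|p-\mu_p(A)|\le1-\varepsilon$, then*
$$\frac{d\mu_p(A)}{dp}\ge V_p(\mu_p(A))\,(\log n-\log\log n-C).$$
*With $C=\log(10/(pq)^4)$, the inequality holds without any restriction on $p$ and $\mu_p(A)$.*

We derive this from a statement in which neither symmetry nor the dimension appears.

THEOREM 4.2. *Let $f$ be a nonconstant monotone Boolean function of mean $m$, and let $\delta=\delta(f)$. Below, $C$ depends only on $\varepsilon\in(0,1)$.*

(i) *For all $p$ and $m$,*
$$I(f)\ge V_p(m)\log\frac{(pq)^3}{37\,\delta}.$$

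(ii) *Let $k\ge2$ be an integer and $C\le\ell\le\log(1/p)$. If $m\le1-\varepsilon$ and $\delta\le p^{k-2}e^{-\ell}$, then*
$$pI(f)\ge h(1-m)\,(k-C/\ell).$$

(iii) *If $|p-m|\le1-\varepsilon$, then*
$$I(f)\ge V_p(m)\Big(\log\frac1{pq\,\delta}-C\Big).$$

In (i) and (ii) we integrate (4) over $\kappa$, with weights chosen so that step $s$ contributes at most $J_s$ in total. By (3), the right-hand side is then controlled by $I(f)$.

PROOF OF (i). Write $V=V_p$, $a=1/h(p)$, $b=1/h(q)$ and $B=1/(pq)$. From $h(x)\le1-x\le\log(1/x)$ we get $pB\le a\le B$ and $qB\le b\le B$. Thus $\gamma=(a+b-B)/2$ lies in $[0,B/2]$.

*Smoothing the profile.* The ratio $h(1-x)/(x(1-x))$ increases with $x$, and $h(x)/(x(1-x))$ decreases. It follows that $V(x)=ah(1-x)$ on $[0,q]$, that $V(x)=bh(x)$ on $[q,1]$, and that $V(x)\le Bx(1-x)$. Direct computation gives $V_\uparrow=a$ on $(0,q)$, and hence $V_\downarrow\le B-a=b-2\gamma$ there. Likewise $V_\downarrow=b$ and $V_\uparrow\le a-2\gamma$ on $(q,1)$. At $q$ we have $V(q)=1$, and $V'$ drops by $2\gamma$. Elsewhere $-B^2\le V''<0$.

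Let $\kappa_0=(pq)^3/3$. We may assume that $\delta<\kappa_0$. For $\kappa\le\kappa_0$, set $\theta=\sqrt{\kappa/\kappa_0}$, $\eta=pq\theta$ and
$$W(x)=V(x)-\frac{\gamma\eta}2\Big(1-\frac{|x-q|}\eta\Big)_+^2.$$
The correction removes the corner at $q$, so $W$ is $K$-regular with
$$K=B^2+\frac\gamma\eta\le\frac{3B^2}{2\theta}=\frac{pq}{2\sqrt{\kappa_0\kappa}}.$$
We have $W\le V$. The difference $W'-V'$ lies in $[-\gamma,0]$ to the left of $q$ and in $[0,\gamma]$ to the right. Therefore $W_\uparrow\le a$ and $W_\downarrow\le b$. By concavity $V(x)\ge(1-|x-q|/\eta)_+$, so $W\ge(1-\theta/4)V$.

*The charge to one step.* For $\kappa$ in a layer $[J_t,L_{t,s})$ of $s$, define
$$r_s(\kappa)=\lambda L_{t,s}+(1-\lambda)J_t,\qquad\lambda=\begin{cases}p(a-pB),&\xi_t=1,\\ q(b-qB),&\xi_t=0.\end{cases}$$
Here $1-\lambda$ equals $p(B-a)$ or $q(B-b)$, so $0\le\lambda\le1$. Set $r_s(\kappa)=\kappa$ for $\kappa<J_s^*$, and $r_s(\kappa)=0$ for $\kappa\ge J_s$. We claim that
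$$r_s(\kappa)\ge pq\kappa\quad(\kappa<J_s),\qquad\int_0^1r_s(\kappa)\frac{d\kappa}\kappa\le J_s. \tag{5}$$
The first inequality follows from $J_t\ge pqL_{t,s}$. For the second, take a layer with $\xi_t=1$ and let $x=L_{t,s}/J_t\in(1,1/p]$. The concave function $(x-1)/\log x=\int_0^1x^v\,dv$ agrees with $\lambda x+1-\lambda$ at $x=1$ and at $x=1/p$. Hence
$$(\lambda x+1-\lambda)\log x\le x-1,$$
which says that the layer contributes at most its length to the integral. Layers with $\xi_t=0$ are treated in the same way, and $(0,J_s^*)$ contributes $J_s^*$. This proves (5).

*Integration.* For $\delta\le\kappa\le\kappa_0$, apply (4) and Lemma 3.1 with $\beta=0$. Inside an excursion, $pqJ_tL_{t,s}\le J_t^2\le\kappa^2$. We obtain
$$\Big(1-\frac\theta4\Big)V(m)\le\mathbb E\sum_s\Big[r_s(\kappa)+\frac{pq\min(J_s,\kappa)^2}{4\sqrt{\kappa_0\kappa}}\Big].$$
Integrate over $[\delta,\kappa_0]$ against $(1-\theta)\,d\kappa/\kappa$. With $J=\min(J_s,\kappa_0)$, the first part of (5) gives
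$$\int_0^{\kappa_0}\frac{pq\min(J_s,\kappa)^2}{4\sqrt{\kappa_0\kappa}}\frac{d\kappa}\kappa\le\frac{2pq\,J^{3/2}}{3\sqrt{\kappa_0}}\le\int_0^{\kappa_0}\theta\,r_s(\kappa)\frac{d\kappa}\kappa.$$
By the second part of (5), step $s$ therefore contributes at most $J_s$. Thus
$$I(f)\ge V(m)\int_\delta^{\kappa_0}\Big(1-\frac{5\theta}4\Big)\frac{d\kappa}\kappa\ge V(m)\Big(\log\frac{\kappa_0}\delta-\frac52\Big).$$
Since $3e^{5/2}<37$, part (i) follows. $\square$

PROOF OF (ii). Now let $B=4/\varepsilon$, and replace $\delta$ by its upper bound $p^{k-2}e^{-\ell}$. By taking $C$ large, we may assume that $\ell$ is large in terms of $\varepsilon$ and that $p\le1/B$. With $u=1-x$, let
$$U(x)=\begin{cases}h(u),&u\ge\varepsilon,\\ u\,(1+\log(1/\varepsilon)-u/\varepsilon),&u\le\varepsilon.\end{cases}$$
For $\nu\in\{1,2\}$, the function $W=\nu U$ is $B$-regular, and hence $W(x)\le\frac B2x(1-x)$. It also satisfies $W_\uparrow\le\nu$.

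On a layer $[J_t,L)$ of $s$, where $L=L_{t,s}$, redefine
$$r_s(\kappa)=(1-pB)L+(B-1)J_t,$$
and keep the previous definition outside the layers. Since $J_t\le L\le J_t/p$, on a layer we have $r_s\ge qL$ and $r_s\ge qBJ_t$. Also $\kappa/2\le r_s(\kappa)\le J_s+B\kappa$ for all $\kappa<J_s$.

To excursions with $\xi_t=1$ we apply Lemma 3.1 with $a=1$ and $\beta=\nu-1$. When $\xi_t=0$, we apply Lemma 2.1 to $f_{t+1}$ and the slope $g(M_\tau)$ from the proof of Lemma 3.1, with $D=B/2$. This gives a bound of $pq\frac B2J_{t+1}\le p\frac B2J_t\le p\,r_s(\kappa)$ per step. As $\xi_t=1$ has conditional probability $p$, inequality (4) becomes, for $\kappa\ge\delta$,
$$\nu h(1-m)\le p\,\mathbb E\sum_s\Big[(1+B\kappa)r_s(\kappa)+\big((\nu-1)J_s+BJ_s^2\big)\mathbb 1_{J_s\le\kappa}\Big]. \tag{6}$$

*A periodic weight.* Let $\Lambda=\log(1/p)$, and let $d(\kappa)$ be the distance from $\log(\kappa/\delta)$ to $[0,\ell]+\Lambda\mathbb Z$. Define
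$$\rho(\kappa)=c\,e^{-d(\kappa)/2},\qquad d\omega=\rho(\kappa)\,d\kappa/\kappa,$$
where $c$ is such that $\omega[\kappa,\kappa/p)=1$ for all $\kappa$. Then $1/(\ell+4)\le c\le1/\ell$, and $\log\rho$ is $\frac12$-Lipschitz as a function of $\log\kappa$. We claim that
$$\int r_s\,d\omega\le J_s. \tag{7}$$
It is again enough to show that a layer contributes at most its length. With $x=L/J_t$ and $w=\omega[J_t,L)$, this reads
$$B(1-px)\,w\le(x-1)(1-w).$$
If $\log x\le\ell/2$, then $w\le\min\{1/2,(x-1)/\ell\}$, and $\ell\ge2B$ suffices.

Suppose that $\log x>\ell/2$. In logarithmic coordinates, the layer is an arc of length $\log x$ on the circle $\mathbb R/\Lambda\mathbb Z$. Its complement has length $\log(1/(px))\ge1-px$. The complement therefore contains an arc of length $1-px$ lying within distance $1+\log x$ of a point where $\rho=c$. Hence $1-w\ge(1-px)c/\sqrt{ex}$. For large $\ell$ we have $(x-1)c/\sqrt{ex}\ge B$, and (7) follows.

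*Integration.* Let $\kappa_0=1/(16B)$ and $\chi(\kappa)=(1-\sqrt{\kappa/\kappa_0})_+$. For $\kappa\le\kappa_0$,
$$(1+B\kappa)\chi(\kappa)\le1-\tfrac12\sqrt{\kappa/\kappa_0}.$$
Let $\delta'=\delta e^{\ell-2B}$. Integrate (6) over $[\delta,1]$ against $\chi\,d\omega$, taking $\nu=2$ below $\delta'$ and $\nu=1$ above. We check that step $s$ contributes at most $J=J_s$ to the sum.

If $J<\delta'$, we use $\rho\le c$ and $r_s\le J+B\kappa$. The contribution is at most
$$c\,\big(J\log(\delta'/\delta)+BJ+BJ^2\log(1/J)\big)\le c\ell J\le J.$$
If $J\ge\delta'$, the term $(\nu-1)J_s$ is absent. When $J\ge\kappa_0$, so is the term $BJ_s^2$, and (7) suffices. When $J<\kappa_0$, the Lipschitz property of $\log\rho$ and the bound $r_s\ge\kappa/2$ give
$$BJ^2\,\omega[J,\kappa_0]\le2B\sqrt{\kappa_0}\,\rho(J)J^{3/2}=\frac{\rho(J)J^{3/2}}{8\sqrt{\kappa_0}}\le\frac12\int_0^J\sqrt{\kappa/\kappa_0}\;r_s\,d\omega,$$
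and (7) suffices again.

Thus $pI(f)\ge h(1-m)\int_\delta^1\nu\chi\,d\omega$. Finally,
$$\omega[\delta,1]=k-2+c\ell,\qquad\omega[\delta,\delta')=c(\ell-2B),\qquad\int_0^1(1-\chi)\,d\omega\le c\Big(2+\log\frac1{\kappa_0}\Big).$$
So the integral is at least $k-C/\ell$. $\square$

PROOF OF (iii). Let $C_0$ be the constant of (ii) for $\varepsilon/2$, and let $p_0=\min\{\varepsilon/2,e^{-C_0}\}$. If $\min(p,q)\ge p_0$, part (i) applies. By duality we may therefore assume that $p<p_0$, so that $m\le1-\varepsilon/2$. Write
$$\log(1/(p\delta))=(k-1)\Lambda+\ell,\qquad k\ge2,\quad0\le\ell<\Lambda=\log(1/p).$$
If $\ell\ge C_0$, use (ii) and the inequality $\Lambda(k-C_0/\ell)\ge(k-1)\Lambda+\ell-C_0$. If $\ell<C_0$ and $k\ge3$, use (ii) with $(k-1,\Lambda)$ in place of $(k,\ell)$.

If $\ell<C_0$ and $k=2$, apply to $g=1-f$ the tensorization inequality $\mathrm{Ent}(g)\le\sum_i\mathbb E\,\mathrm{Ent}_i(g)$; see [6]. Here $\mathrm{Ent}(g)=\mathbb E[g\log g]-\mathbb Eg\log\mathbb Eg$, and $\mathrm{Ent}_i$ integrates only over bit $i$. This gives $h(1-m)\le h(q)I(f)\le pI(f)$.

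In all three cases,
$$h(p)I(f)\ge h(1-m)\big(\log(1/(p\delta))-2C_0\big).$$
Since $q\ge1/2$, part (iii) follows. $\square$

PROOF OF THEOREM 4.1. Let $f=\mathbb 1_A$ and $r=I(f)/V_p(m)$. We may assume that $r\le\log n$. Since $V_p\le1/(4pq)$, we have $pq\,\delta(f)\le r/(4n)\le\log n/(4n)$. Insert this bound in (iii) and in (i). $\square$

With the variance in place of $V_p$, the same scheme can be carried out with no loss and without monotonicity.

THEOREM 4.3. *Let $p\le1/2$, let $f$ be any nonconstant Boolean function, and let $\delta=\delta(f)$. Then*
$$I(f)\ge\frac{\mathrm{Var}(f)}{h(p)}\cdot\frac{\log(1/(p\delta))}{1-p\delta}.$$
*Equality holds for $f=x_1x_2\cdots x_k$, for every $k\ge1$.*

PROOF. The function
$$F(x)=\frac{qx\log_p(px)}{1-px}=\frac q{\log(1/p)}\int_0^1\frac{x\,dv}{v+(1-v)px}$$
is concave and increasing on $(0,\infty)$, and $F(0+)=0$. Let $z\mapsto R(x)z+y(x)$ be the affine function that agrees with $F$ at $x$ and at $x/p$. Then $R$ is nonnegative and nonincreasing, and $y\ge0$. For $x\le z\le x/p$, concavity gives $R(x)z+y(x)\le F(z)=R(z)z+y(z)$, that is,
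$$z\,(R(x)-R(z))\le y(z)-y(x). \tag{8}$$
Evaluating the affine function at $x^2$, we also find
$$R(x)x^2+y(x)=\frac{1-px}qF(x)-\frac{p(1-x)}qF(x/p)=x. \tag{9}$$

Let $D_s=\mathbb E_s(M_{s+1}-M_s)^2/(pq)$, so that $D_s\le J_s^2$ and $\mathbb E\sum_sD_s=\mathrm{Var}(f)/(pq)$. Let $H_s=\max(J_s,\delta)$. Sum Lemma 2.2, with $\phi(x)=x^2$, over the excursions above $\kappa$, and integrate against $-dR(\kappa)$ on $[\delta,1]$. As $p\le q$, inequality (8) applies to the part of each layer that lies above $\delta$. Hence
$$\mathbb E\sum_sD_s\,(R(\delta)-R(H_s))\le\mathbb E\sum_s(y(H_s)-y(\delta)).$$
Lemma 2.2 also gives $\mathbb E\sum_sD_s\le\mathbb E\sum_s\min(J_s,\delta)$. Multiplying this by $y(\delta)/\delta$ and adding, we get
$$\frac{F(\delta)}\delta\frac{\mathrm{Var}(f)}{pq}\le\mathbb E\sum_s\Big[R(H_s)J_s^2+y(H_s)-y(\delta)+\frac{y(\delta)}\delta\min(J_s,\delta)\Big].$$
By (9), the bracket equals $J_s$ when $J_s\ge\delta$, and is at most $J_s$ otherwise. Now (3) gives the inequality. A conjunction of $k$ bits has $\delta=p^{k-1}$, $I=kp^{k-1}$ and variance $p^k(1-p^k)$, so it gives equality. $\square$

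At $p=1/2$, Theorem 4.3 implies $\delta(f)\ge2\exp(-\frac{\log2}2I(f)/\mathrm{Var}(f))$. The exponent $(\log2)/2$ is the one conjectured in [3] for a related bound on $\sum_iI_i(f)^2$, which we do not treat.

We now collect some consequences. Let $p(x)$ be the value of $p$ at which $\mu_p(A)=x$.

COROLLARY 4.4. *In* (b), (c) *and* (d), *the set $A$ is nontrivial, monotone and symmetric, and $m=\mu_p(A)$.*

(a) *The lower bound in* (1) *holds for all $n\ge3$.*

(b) *For each $p\le1/2$ there is a constant $C_p$ such that*
$$\frac{d\mu_p(A)}{dp}\ge\frac{\log n-C_p}{h(p)}\,m(1-m).$$

(c) *Suppose that $p\to0$, that $m\le1-\varepsilon$, and that the integer $k=k(n)\ge2$ satisfies $np^{k-1}/k\to\infty$. Then*
$$p\,\frac{d\mu_p(A)}{dp}\ge(k-o(1))\,h(1-m).$$
*For $p=n^{-\alpha+o(1)}$ with $0<\alpha<1$, one may take $k=\lceil1/\alpha\rceil$.*

(d) *For $0<x<x'\le1/2$ and $n$ large, with $C$ depending only on $x$,*
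$$p(x')-p(x)\le\frac1{e\,(\log n-\log\log n-C)}\,\log\frac{\log(1-x')}{\log(1-x)}.$$

PROOF. (a) At $p=1/2$, every Boolean function can be replaced by a monotone one with the same mean, without increasing any influence [5]. Since $V_{1/2}(1/2)=1$ and $37\cdot64<e^8$, Theorem 4.2(i) gives $n\delta\ge\log(1/\delta)-8$. The claim follows if $n\delta\le\log n$, and is trivial otherwise.

(b) Let $v=m(1-m)$ and $r=h(p)I(\mathbb 1_A)/v$. We may assume that $n$ is large and $r\le\log n$. From $h(q)\le h(p)$ and $-\log(1-x)\ge x+x^2/2$, we get $h(p)V_p(m)\ge v(1+v/2)$. With $z=v\log n$, Theorem 4.2(i) yields, for some $c_p>0$,
$$r\ge\Big(1+\frac v2\Big)\log\frac{c_pn}z\ge\log(c_pn)+\frac z4-\log z.$$
The function $z/4-\log z$ is bounded below.

(c) We may assume that $pI(\mathbb 1_A)\le k$, so that $\delta\le k/(pn)$. Apply Theorem 4.2(ii) with $e^\ell=\min\{1/p,\ np^{k-1}/k\}$.

(d) Since $h\le1/e$, we have $V_p(m)\ge e\,h(1-m)$ for $m\le1/2$. Integrate Theorem 4.1, using the fact that $\log\log\frac1{1-m}$ has derivative $1/h(1-m)$. $\square$

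**5. Sharpness of the bounds.** Let $T_{k,N}$ be the tribes set [1]. It has $n=kN$ bits, split into $N$ groups of size $k$, and requires some group to consist of ones. Put $j=p^k$ and $u=1-\mu_p(T_{k,N})=(1-j)^N$. Every influence equals $\delta=uj/(p(1-j))\le j/(pq)$. Since $Nj\le\log(1/u)$,
$$pI\le\frac{k\,h(u)}{1-j},\qquad\text{and hence}\qquad I\le\frac{h(u)}{h(p)}\Big(\log\frac1j+1\Big). \tag{10}$$
Thus *every* tribes set of measure $m\le q$ satisfies
$$I\le V_p(m)\Big(\log\frac1{pq\,\delta}+1\Big).$$
The dual sets do the same for $m\ge q$. This matches Theorem 4.2(iii), uniformly in $p$. Particular choices of the parameters match the other statements, along infinite sequences of dimensions.

- *Theorem 4.1.* Fix $p$ and $m\le q$, let $k\to\infty$, and take the largest $N$ with $\mu_p(T_{k,N})\le m$. The measure tends to $m$, and $\log(1/j)=\log n-\log\log n+O(1)$. So (10) is a matching upper bound. For $m\ge q$, use duality.
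- *Corollary 4.4(b).* Take $N=\lceil1/(kj)\rceil$. Then $\log(1/j)=\log n+O(1)$ and $h(u)=u(1-u)(1+O(1/k))$.
- *Corollary 4.4(c).* Fix $k\ge2$ and $0\le\beta<1$, and let $p\to0$. Replace each bit of $T_{k,N}$ by the disjunction of $\lfloor p^{-\beta}\rfloor$ bits. This has bias $p'\sim p^{1-\beta}$, and $p\,dp'/dp\le p'$. Choose $N$ of order $(p')^{-k}$ so that the measure tends to a prescribed $m$. By (10), $pI\le(k+o(1))h(1-m)$. Here $p=n^{-\alpha+o(1)}$, and $1/\alpha=k-(k-1)\beta$ ranges over $(k-1,k]$.
- *Corollary 4.4(d).* Take $N=\lfloor e^k\rfloor$. Then $k=\log n-\log\log n+O(1)$ and
$$p(x)=\frac1e\Big(1+\frac1k\log\log\frac1{1-x}+O(k^{-2})\Big).$$

Tribes are nearly balanced only for special values of $n$. To reach every large $n$, we tune the probability of each group with a few shared bits.

LEMMA 5.1. *The upper bound in* (1) *holds for all large $n$.*

PROOF. Let $p=1/2$ and
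$$j_0=\frac{\log n-\log\log n+3/2}n,\qquad k=\lfloor\log_2(1/j_0)\rfloor,\qquad d=\lceil2\log_2k\rceil.$$
Round $2^kj_0$ up to a multiple $\zeta\in(1/2,1]$ of $2^{-d}$, and let $j=\zeta2^{-k}=j_0(1+O(k^{-2}))$.

A *block* is a complete binary tree with $d$ levels. It carries one bit at each vertex and $k$ further private bits at each leaf. Let $y_1,\dots,y_d$ be the vertex bits on the path from a leaf to the root. The leaf is *satisfied* if its private bits are all ones and $\sum_r2^{-r}y_r\ge1-\zeta$. This has probability $j$. The block is satisfied if one of its leaves is. By inclusion–exclusion, this has probability $P=2^{d-1}j\,(1+O(2^{d-k}))$.

A private bit has influence at most $2j$ on its block. A bit $y_r$ serves $2^{r-1}$ leaves and has influence at most $2^{1-r-k}$ on each. Its influence on the block is therefore at most $2^{-k}\le2j$.

Take the disjunction of as many disjoint blocks as possible while keeping the mean at most $1/2$. Then add conjunctions of $k+1,k+2,\dots,2k$ fresh bits, each time as many as the same constraint allows. These use $O(k^3)$ bits and bring the mean within $2^{-2k}$ of $1/2$. There are at most $(\log2)/P$ blocks, so the total number of bits is at most
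$$(1+o(1/k))\frac{(k+2)\log2}j\le\frac{\log n-\log\log n+2\log2+o(1)}{j_0}<n.$$

Each bit has influence at most $2j$ on its own block or conjunction. All the other blocks and conjunctions fail with probability $\frac12+o(1/k)$. So every influence is at most $j_0(1+o(1/k))$. Add dummy bits to reach $n$, and add points of total mass at most $2^{-2k}$ to make the function exactly balanced. This changes each influence by at most $2^{1-2k}=o(1/n)$. The resulting function has $n\,\delta(f)\le\log n-\log\log n+3/2+o(1)$. $\square$

For fixed $p$, we have not determined the bounded term in Theorem 4.1 or in (1). In particular, we do not know whether tribes are exact minimizers in the dimensions where they exist. Nor do we know whether the constant in Theorem 4.1 stays bounded near the two excluded corners, where our bound on it is $O(\log(1/(pq)))$.
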